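# Pólya's conjecture for Cartesian products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pólya conjectured in 1954 that the Dirichlet eigenvalue counting function of a Euclidean domain never exceeds the leading term of Weyl's law. Laptev showed that this property passes to a Cartesian product from any factor of dimension at least two. We prove that when the number of factors exceeds an absolute constant, no hypothesis on the factors is needed: the conjecture holds for every such product of open sets of finite measure, whatever their dimensions, topology and boundary regularity. In particular, it holds for all sufficiently high Cartesian powers of any open set of finite measure. The main ingredient is an upper bound on the counting function of an arbitrary open set. Its remainder has the order of the second Weyl term, with no logarithmic loss and with a constant independent of the dimension. We obtain it by treating one coordinate as time and following the argument of a determinant. The conjecture for general domains, and for general products of two domains, is not settled here.

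## §1. Weyl's law and Pólya's conjecture

Let $\Omega\subset\mathbb R^d$ be a non-empty open set of finite measure. The Dirichlet Laplacian on $\Omega$ has discrete spectrum
$$0<\lambda_1(\Omega)\le\lambda_2(\Omega)\le\dots,$$
listed with multiplicities. For $E>0$ put
$$\mathcal N_\Omega(E):=\#\{n:\lambda_n(\Omega)\le E\},\qquad W_\Omega(E):=C_d|\Omega|E^{d/2},\qquad C_d:=\frac1{(4\pi)^{d/2}\,\Gamma(\frac d2+1)} .$$
Weyl's law says that $\mathcal N_\Omega(E)/W_\Omega(E)\to1$ as $E\to\infty$. Pólya's conjecture [Pol54], in the Dirichlet case, is the inequality
$$\mathcal N_\Omega(E)\le W_\Omega(E)\qquad\text{for all }E>0. \tag{1.1}$$

Pólya proved (1.1) for tiling domains [Pol61]. Filonov, Levitin, Polterovich and Sher proved it for balls and circular sectors [FLPS23] and for annuli [FLPS26], and Li proved it for spherical shells [Li]. Tang and Wang recently proved it for all bounded simply connected planar domains [TW]; see also [Bau]. For arbitrary open sets, the Berezin–Li–Yau inequality [Ber, LY] gives (1.1) up to a constant factor, which Speciel has reduced to $3/2$ in the plane [Spe].

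The results closest to ours concern products. Laptev [Lap, Theorem 2.8] showed that $\Omega_1\times\Omega_2$ satisfies (1.1) if $\Omega_1$ does and has dimension at least two. He and Wang [HW] proved (1.1) for products of suitably regular domains when one factor is scaled down by a sufficiently small amount, which depends on both factors. Our main result requires no smallness, no regularity, and no knowledge of (1.1) for any factor.

**Theorem 1.1.** *There is an absolute constant $r_0$ with the following property. Let $r\ge r_0$, and let $\Omega_j\subset\mathbb R^{d_j}$, $j=1,\dots,r$, be arbitrary non-empty open sets of finite measure, of arbitrary dimensions. Then $\Omega=\Omega_1\times\dots\times\Omega_r$ satisfies*
$$\mathcal N_\Omega(E)<W_\Omega(E)\qquad\text{for all }E>0 .$$

The proof gives $r_0=3045$. We have not tried to optimise this number.

**Corollary 1.2.** *For every non-empty open set $\Omega\subset\mathbb R^d$ of finite measure and every $r\ge r_0$, the Dirichlet Pólya conjecture holds for $\Omega^r\subset\mathbb R^{dr}$.*

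Our estimates measure the boundary by a quantity which makes sense for every set of finite measure. Let $\chi$ be the indicator function of $\Omega$, and let $e^{\tau\Delta}$ be the heat semigroup of the whole space. The *heat loss* of $\Omega$ at time $\tau>0$ is
$$\beta_\Omega(\tau):=1-\frac{\langle e^{\tau\Delta}\chi,\chi\rangle}{|\Omega|}\in(0,1).$$
For a bounded smooth domain, $\beta_\Omega(\tau)\sim\sqrt{\tau/\pi}\,|\partial\Omega|/|\Omega|$ as $\tau\to0$. Hence $W_\Omega(E)\beta_\Omega(d/E)$ has the order of the second Weyl term, as regards both $E$ and $d$.

The principal step is the following bound.

**Theorem 1.3.** *Let $d\ge2$, and let $\Omega\subset\mathbb R^d$ be a non-empty open set of finite measure. Then for all $E>0$,*
$$\mathcal N_\Omega(E)\le W_\Omega(E)\Big(1+190\,\beta_\Omega\Big(\frac d{2E}\Big)\Big).$$

Remainder estimates obtained by Dirichlet–Neumann bracketing, starting with Courant's [CH], lose a factor $\log E$; see [FL, JL] for recent work on rough domains. Our argument could not absorb such a loss. It also relies on the constant being the same in all dimensions.

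We pair Theorem 1.3 with a form of Berezin's inequality in which the same quantity appears with a favourable sign. For $\sigma\ge0$ write
$$I_{\sigma,d}(E):=(2\pi)^{-d}\int_{\mathbb R^d}(E-|\xi|^2)_+^\sigma\,d\xi .$$
This is a constant multiple of $E^{\sigma+d/2}$.

**Theorem 1.4.** *Let $d\ge1$ and $\sigma\ge2$, and let $\Omega\subset\mathbb R^d$ be a non-empty open set of finite measure. Then for all $E>0$,*
$$\sum_n\big(E-\lambda_n(\Omega)\big)_+^\sigma\le|\Omega|\,I_{\sigma,d}(E)\Big(1-\beta_\Omega\Big(\frac{2\sigma+d}{8E}\Big)\Big).$$

Its proof is a short variant of the convexity arguments of [Ber, Lap, LS]; for other improvements of Berezin's inequality see [FLP] and the references there. Together, Theorems 1.3 and 1.4 show that in a product the boundary of one factor can pay for the remainder of the other.

**Theorem 1.5.** *Let $\Omega_1\subset\mathbb R^{d_1}$ and $\Omega_2\subset\mathbb R^{d_2}$ be non-empty open sets of finite measure, with $d_1\ge5$ and $d_2\ge1$. For $E>0$ put $\tau=(d_1+d_2-1)/(8E)$. Then*
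$$\mathcal N_{\Omega_1\times\Omega_2}(E)\le W_{\Omega_1\times\Omega_2}(E)\,\big(1+608\,\beta_{\Omega_1}(\tau)\big)\big(1-\beta_{\Omega_2}(\tau)\big).$$

The main theorem follows at once.

*Proof of Theorem 1.1.* Fix $E>0$ and put $\tau=(d_1+\dots+d_r-1)/(8E)$. Number the factors so that the numbers $b_j:=\beta_{\Omega_j}(\tau)$ are non-decreasing; this numbering may depend on $E$. Put
$$\Omega'=\Omega_1\times\dots\times\Omega_5,\qquad\Omega''=\Omega_6\times\dots\times\Omega_r .$$
The heat kernel factorises, so $1-\beta$ is multiplicative under Cartesian products. Therefore
$$\beta_{\Omega'}(\tau)\le5b_5,\qquad1-\beta_{\Omega''}(\tau)\le(1-b_5)^{r-5}.$$
Since $b_5>0$, Theorem 1.5 gives
$$\frac{\mathcal N_\Omega(E)}{W_\Omega(E)}\le(1+3040\,b_5)(1-b_5)^{r-5}<e^{(3045-r)b_5},$$
which is at most one for $r\ge3045$. ∎

For two factors we obtain a scale-invariant criterion of the type considered in [HW]. It imposes no regularity on the thin factor.

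**Corollary 1.6.** *Let $\Omega_1\subset\mathbb R^{d_1}$, $d_1\ge5$, be a non-empty open set of finite measure and finite perimeter $P$. Let $\Omega_2$ be a non-empty open set of finite measure lying between two parallel hyperplanes at distance at most $10^{-7}|\Omega_1|/P$. Then (1.1) holds for $\Omega_1\times\Omega_2$.*

**Remark 1.7.** Inequality (1.1) passes from a domain to any domain which tiles it [FLPS23]. Theorem 1.1 therefore also covers sets which are not products. An example is the part of $\Omega^r$ on which the first coordinates of the $r$ points of $\Omega$ are in increasing order. ◀

**Remark 1.8.** These results fall short of Pólya's conjecture itself. To reach all products of two sets by this method, one would need to replace $608$ by $1$ in Theorem 1.5, which we cannot do. We do not consider the Neumann problem. ◀

### Plan of the paper

In §2 we record the properties of the heat loss. In §3 we prove an abstract counting lemma for forms in one variable. It is applied in §4, the core of the paper, to prove Theorem 1.3. Theorem 1.4 is proved in §5, and Theorem 1.5 and Corollary 1.6 in §6.

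## §2. The heat loss of a set

We write $\hat f(q)=\int e^{-iq\cdot x}f(x)\,dx$, and we denote the Hilbert–Schmidt norm by $\|\cdot\|_2$. By Plancherel's theorem,
$$d\mathsf p(q):=\frac{|\hat\chi(q)|^2}{(2\pi)^d|\Omega|}\,dq$$
is an even probability measure on $\mathbb R^d$, and
$$\beta_\Omega(\tau)=\int\big(1-e^{-\tau|q|^2}\big)\,d\mathsf p(q). \tag{2.1}$$
In particular, $\beta_\Omega$ is increasing.

We also need an expression in terms of translations. For $h\in\mathbb R^d$ put
$$\delta(h):=\frac{|\Omega\setminus(\Omega+h)|}{|\Omega|}=\frac{\|\chi-\chi(\cdot-h)\|_{L^1}}{2|\Omega|}.$$
If $X$ is a standard Gaussian vector in $\mathbb R^d$, then
$$\beta_\Omega(\tau)=\mathbb E\,\delta\big(\sqrt{2\tau}\,X\big). \tag{2.2}$$
The triangle inequality in $L^1$ gives the familiar subadditivity (see, for example, [Gal])
$$\delta(mh)\le m\,\delta(h),\qquad m\in\mathbb N. \tag{2.3}$$

**Lemma 2.1.** *For all $\tau,\ell>0$,*
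$$\beta_\Omega(\ell^2\tau)\le(1+\ell)\,\beta_\Omega(\tau), \tag{2.4}$$
*and*
$$\int\min\big\{1,(\tau|q|^2)^{3/4}\big\}\,d\mathsf p(q)\le\frac{19}3\,\beta_\Omega(\tau). \tag{2.5}$$

*Proof.* Let $m=\lceil\ell\rceil\le1+\ell$. By monotonicity, (2.2) and (2.3), we have $\beta_\Omega(\ell^2\tau)\le\beta_\Omega(m^2\tau)\le m\beta_\Omega(\tau)$. This proves (2.4).

For $s>0$, keeping only $\ell\ge\max\{1,1/s\}$ in the integral, we get
$$\int_1^\infty\big(1-e^{-\ell^2s^2}\big)\ell^{-5/2}\,d\ell\ge\frac23(1-e^{-1})\min\{1,s^{3/2}\}.$$
Take $s=\sqrt\tau\,|q|$ and integrate with respect to $\mathsf p$. By (2.1) and (2.4), the left-hand side of (2.5) is at most
$$\frac{3}{2(1-e^{-1})}\,\beta_\Omega(\tau)\int_1^\infty(1+\ell)\ell^{-5/2}\,d\ell=\frac4{1-e^{-1}}\,\beta_\Omega(\tau),$$
and $4/(1-e^{-1})<19/3$. ∎

## §3. A counting lemma

The next lemma is a matrix version of Prüfer's angle method; compare [Atk, Chapter 10]. The principle that the total rotation of eigenphases is controlled by a trace is also found in the theory of Volterra operators [GK], and it is central to [TW]. We give a direct proof in the form we need.

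**Lemma 3.1.** *Let $\mathcal H$ and $\mathcal K$ be separable Hilbert spaces. Let $Z(t):\mathcal K\to\mathcal H$, $t\in\mathbb R$, be a measurable family of operators with $\int\|Z(t)\|_2^2\,dt<\infty$. Let $V$ be a finite-dimensional complex vector space. Suppose that to each $u\in V$ there correspond, linearly, functions $\psi_u\in C^1_c(\mathbb R;\mathcal H)$ and $w_u\in L^2(\mathbb R;\mathcal K)$ such that $\dot\psi_u=Zw_u$ almost everywhere, and*
$$\int\|w_u\|^2\,dt<\int\|Z^*\psi_u\|^2\,dt\qquad\text{for all }u\ne0 . \tag{3.1}$$
*Then*
$$\dim V\le\frac1\pi\int\|Z(t)\|_2^2\,dt .$$

*Proof.* Identify $V$ with $\mathbb C^N$. Define operators on $\mathbb C^N$ by
$$\Psi(t)u=\psi_u(t),\qquad F(t)u=w_u(t),\qquad Y=Z^*\Psi .$$
For $\varepsilon>0$ consider the absolutely continuous family of $N\times N$ matrices
$$A(t):=\int_{-\infty}^t(F^*F-Y^*Y)\,ds-i\,\Psi(t)^*\Psi(t)+(\varepsilon-i\varepsilon^2)I .$$
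The matrix
$$D:=-\operatorname{Im}A=\Psi^*\Psi+\varepsilon^2I$$
is positive definite, so the eigenvalues of $A(t)$ lie in the open lower half-plane. Let $\theta(t)$ be the sum of their arguments, each taken in $(-\pi,0)$. This is a continuous branch of $\arg\det A(t)$. Hence, with $G=A^{-1}$,
$$\dot\theta=\operatorname{Im}\operatorname{tr}(G\dot A)\quad\text{almost everywhere}.$$

Since $\dot\Psi=ZF$, we have $\frac d{dt}\Psi^*\Psi=F^*Y+Y^*F$. Setting $M=F-iY$, we obtain
$$\dot A=F^*F-Y^*Y-i(F^*Y+Y^*F)=M^*M-2i\,Y^*M .$$
Moreover, $\operatorname{Im}G=GDG^*\ge G\Psi^*\Psi G^*$, and $Y^*=\Psi^*Z$. Therefore
$$\begin{aligned}\dot\theta&=\operatorname{tr}\big(M(\operatorname{Im}G)M^*\big)-2\operatorname{Re}\operatorname{tr}(MG\Psi^*Z)\\&\ge\|MG\Psi^*\|_2^2-2\|MG\Psi^*\|_2\|Z\|_2\ \ge\ -\|Z\|_2^2 .\end{aligned} \tag{3.2}$$

At $t=-\infty$ we have $A=(\varepsilon-i\varepsilon^2)I$, so $\theta(-\infty)\to0$ as $\varepsilon\to0$. By (3.1), $A(+\infty)$ is the sum of $(\varepsilon-i\varepsilon^2)I$ and a fixed negative definite matrix. Thus $\theta(+\infty)\to-\pi N$. Integrating (3.2) and letting $\varepsilon\to0$ finishes the proof. ∎

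## §4. Proof of Theorem 1.3

**Remark 4.1.** We first describe the idea informally. Regard the first coordinate as time. At energy one, a transverse wave of frequency $\xi$ oscillates in time with frequency $\sqrt{1-|\xi|^2}$ if $|\xi|<1$, and it does not oscillate if $|\xi|>1$.

Lemma 3.1 counts the oscillating waves. If we use the free frequency cut off to the current cross-section of $\Omega$, the count is exactly the Weyl term. The errors arise because this cut-off does not commute with functions of $\xi$. They are squared Hilbert–Schmidt norms of commutators, so they involve only the boundary. No averaging over energies and no partition into cubes takes place, and this is why no logarithm appears. ◀

By scaling we may assume that $E=1$. The right-hand side in Theorem 1.3 is continuous in $E$, so it is enough to bound the number $N$ of eigenvalues strictly below $1$. By the variational principle, there is an $N$-dimensional space $V_0\subset C_c^\infty(\Omega)$ on which the form
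$$\mathcal Q[u]:=\int_\Omega\big(|\nabla u|^2-|u|^2\big)$$
is negative definite.

Put $n=d-1$, and write points of $\mathbb R^d$ as $(t,x)\in\mathbb R\times\mathbb R^n$. We view $u$ as a function of $t$ with values in $L^2(\mathbb R^n)$. Let $\chi_t$ denote multiplication by the indicator function of the cross-section $\{x:(t,x)\in\Omega\}$. Define
$$\kappa(\xi)=(1-|\xi|^2)_+^{1/2},\qquad\mu(\xi)=(|\xi|^2-1)_+^{1/2},\qquad\xi\in\mathbb R^n,$$
and use the same letters for the corresponding Fourier multipliers in $x$. Let $\Pi$ be the projection onto the frequencies $|\xi|<1$, and let $\Pi^\perp=I-\Pi$. With all norms taken in $L^2(\mathbb R^n)$,
$$\mathcal Q[u]=\int\big(\|\dot u\|^2-\|\kappa u\|^2+\|\mu u\|^2\big)\,dt,\qquad\chi_tu=u,\quad\chi_t\dot u=\dot u . \tag{4.1}$$

### Splitting the form

Since $u=\chi_tu$ and $\kappa\Pi^\perp=0$,
$$(I-\chi_t)\kappa u=[\kappa,\chi_t]u=[\kappa,\chi_t]\Pi u+\kappa\chi_t\Pi^\perp u .$$
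Consequently,
$$\|\kappa u\|^2\le\|\chi_t\kappa u\|^2+2\|[\kappa,\chi_t]\Pi u\|^2+2\|\kappa\chi_t\Pi^\perp u\|^2 .$$
Substituting this into (4.1) and sharing out the term $\|\dot u\|^2$, we get $\mathcal Q\ge\mathcal Q_1+\mathcal Q_2$, where
$$\mathcal Q_1[u]=\int\Big(\|\Pi\dot u\|^2+\tfrac12\|\Pi^\perp\dot u\|^2-\|\chi_t\kappa u\|^2-2\|[\kappa,\chi_t]\Pi u\|^2\Big)dt,$$
$$\mathcal Q_2[u]=\int\Big(\tfrac12\|\Pi^\perp\dot u\|^2+\|\mu u\|^2-2\|\kappa\chi_t\Pi^\perp u\|^2\Big)dt .$$

The Hilbert–Schmidt norms below are all computed in the same way. Write $q=(q_0,q')\in\mathbb R\times\mathbb R^n$. For a function $f\ge0$ on $\mathbb R^n\times\mathbb R^n$, put
$$\mathcal I[f]:=\frac{|\Omega|}{(2\pi)^n}\int d\mathsf p(q)\int_{|\xi|<1}f(\xi,\xi+q')\,d\xi .$$
Suppose that $T(t)$ has the kernel $(2\pi)^{-n}\hat\chi_t(\xi-\xi')\,a(\xi,\xi')$ in the Fourier representation, where $a=0$ for $|\xi|\ge1$. Plancherel's theorem in $t$ and the evenness of $\mathsf p$ give
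$$\int\|T(t)\|_2^2\,dt=\mathcal I\big[|a|^2\big]. \tag{4.2}$$
Inside $\mathcal I[\,\cdot\,]$ we abbreviate $\kappa=\kappa(\xi)$, $\kappa'=\kappa(\xi')$ and $\mu'=\mu(\xi')$, and we write $\mathbf 1'$ for the indicator function of $\{|\xi'|>1\}$. The quantities $\mathcal I[\,\cdot\,]$ which occur are all finite, by Lemma 4.4 below.

### The non-oscillating waves

For $\mathcal Q_2$ we use the Birman–Schwinger principle.

**Lemma 4.2.** *There is a subspace $V\subset V_0$ on which $\mathcal Q_2\ge0$, and whose codimension is at most $\sqrt2\,\mathcal I[\kappa^2\mathbf 1'/\mu']$.*

*Proof.* Let $\omega$ be the variable dual to $t$. Define $h\in L^2(\mathbb R^d)$ by
$$\hat h(\omega,\xi)=\big(\tfrac12\omega^2+\mu(\xi)^2\big)^{1/2}\,\mathbf 1_{|\xi|>1}\,\hat u(\omega,\xi).$$
Then $\mathcal Q_2[u]=\|h\|^2-\|Bh\|^2$, where $B$ is the operator on $L^2(\mathbb R^d)$ with Fourier kernel
$$\sqrt2\,(2\pi)^{-d}\,\kappa(\xi)\,\hat\chi(\omega-\omega',\xi-\xi')\,\big(\tfrac12\omega'^2+\mu(\xi')^2\big)^{-1/2}\,\mathbf 1_{|\xi'|>1}.$$
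Since
$$\frac1{2\pi}\int\frac{d\omega'}{\frac12\omega'^2+\mu'^2}=\frac1{\sqrt2\,\mu'},$$
we have $\|B\|_2^2=\sqrt2\,\mathcal I[\kappa^2\mathbf 1'/\mu']$. At most $\|B\|_2^2$ singular values of $B$ exceed one. Let $V$ consist of those $u$ for which $h$ is orthogonal to the corresponding singular vectors. ∎

### The oscillating waves

The form $\mathcal Q_1\le\mathcal Q-\mathcal Q_2$ is negative definite on $V$.

**Lemma 4.3.** *We have*
$$\dim V\le\frac1\pi\,\mathcal I\Big[\kappa+\kappa\mathbf 1'+\frac{2(\kappa-\kappa')^2}{\kappa}\Big].$$

*Proof.* Put $S=\Pi+\sqrt2\,\Pi^\perp$ and $Z_1(t)=\kappa^{1/2}\chi_tS$. Let $Z_2(t)$ be the operator with Fourier kernel
$$\sqrt2\,(2\pi)^{-n}\,\hat\chi_t(\xi-\xi')\,\frac{\kappa(\xi')-\kappa(\xi)}{\kappa(\xi)^{1/2}}\,\mathbf 1_{|\xi|<1}.$$
Then $Z_2^*\kappa^{1/2}=\sqrt2\,[\kappa,\chi_t]\Pi$. We apply Lemma 3.1 with $\mathcal H=L^2(\mathbb R^n)$, $\mathcal K=\mathcal H\oplus\mathcal H$, and
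$$Z=(Z_1,Z_2),\qquad\psi_u=\kappa^{1/2}u,\qquad w_u=(S^{-1}\dot u,\,0).$$

As $\chi_t\dot u=\dot u$, we have $Zw_u=\kappa^{1/2}\dot u=\dot\psi_u$. Further,
$$\|w_u\|^2=\|\Pi\dot u\|^2+\tfrac12\|\Pi^\perp\dot u\|^2,$$
and, because $S\ge I$,
$$\|Z^*\psi_u\|^2=\|S\chi_t\kappa u\|^2+2\|[\kappa,\chi_t]\Pi u\|^2\ge\|\chi_t\kappa u\|^2+2\|[\kappa,\chi_t]\Pi u\|^2 .$$
So (3.1) follows from the negativity of $\mathcal Q_1$. Finally, (4.2) gives
$$\int\|Z_1\|_2^2\,dt=\mathcal I[\kappa+\kappa\mathbf 1'],\qquad\int\|Z_2\|_2^2\,dt=\mathcal I\big[2(\kappa-\kappa')^2/\kappa\big].\qquad∎$$

The integral of $2\kappa$ over $\mathbb R^n$ is the volume of the unit ball of $\mathbb R^d$. Hence $\mathcal I[\kappa]/\pi=W_\Omega(1)$. Lemmas 4.2 and 4.3 now yield
$$N\le W_\Omega(1)+\mathcal I[f],\qquad f:=\frac{\kappa\mathbf 1'}\pi+\frac2\pi\,\frac{(\kappa-\kappa')^2}\kappa+\sqrt2\,\frac{\kappa^2\mathbf 1'}{\mu'} . \tag{4.3}$$

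### Estimating the remainder

The estimate of $\mathcal I[f]$ reduces to a one-dimensional integral. Let $k(y)=(1-y^2)_+^{1/2}$, and for $s\ge0$ put
$$\Phi(s):=\int_{-1}^1\left(\frac{k(y)\mathbf 1_{y+s>1}}\pi+\frac2\pi\,\frac{(k(y)-k(y+s))^2}{k(y)}+\frac{\sqrt2\,k(y)^2\,\mathbf 1_{y+s>1}}{\sqrt{(y+s)^2-1}}\right)dy .$$

**Lemma 4.4.** *For all $s\ge0$, we have $\Phi(s)\le15\min\{1,s^{3/2}\}$.*

*Proof.* Denote the integrals of the three terms by $\Phi_1,\Phi_2,\Phi_3$. In $\Phi_1$ and $\Phi_3$ we substitute $z=y+s-1>0$, and note that
$$k(y)^2\le\min\{1,2(s-z)\},\qquad(y+s)^2-1\ge2z .$$

First, $\Phi_1\le\frac12$ and $\Phi_2\le\frac2\pi\int_{-1}^1k^{-1}\,dy=2$. Since $z$ ranges over an interval of length at most two, $\Phi_3\le\int_0^2z^{-1/2}\,dz=2\sqrt2$. Thus $\Phi<6$.

Next,
$$\Phi_1\le\frac1\pi\int_0^s\sqrt{2(s-z)}\,dz=\frac{2\sqrt2}{3\pi}s^{3/2},\qquad\Phi_3\le2\int_0^s\frac{s-z}{\sqrt z}\,dz=\frac83s^{3/2}.$$
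The function $k^2$ is $2$-Lipschitz on $\mathbb R$, so
$$(k(y)-k(y+s))^2\le\min\{2s,\,4s^2/k(y)^2\}.$$
Substituting $y=\cos\phi$, and using $\sin\phi\ge2\phi/\pi$ on $[0,\pi/2]$, we find
$$\Phi_2\le\frac4\pi\int_0^\infty\min\Big\{2s,\frac{\pi^2s^2}{\phi^2}\Big\}\,d\phi=8\sqrt2\,s^{3/2}.$$
The sum of the three constants is less than $15$. ∎

Fix $q$ with $q'\ne0$. Decompose $\xi$ into its component along $q'$ and its orthogonal component $\xi_\perp\in\mathbb R^{d-2}$. The points $\xi$ and $\xi+q'$ have the same $\xi_\perp$. Put $\rho=(1-|\xi_\perp|^2)^{1/2}$ and rescale the parallel component by $\rho$. Each term of $f$ is homogeneous of degree one under this rescaling, so
$$\int_{|\xi|<1}f(\xi,\xi+q')\,d\xi=\int_{|\xi_\perp|<1}\rho^2\,\Phi\big(|q'|/\rho\big)\,d\xi_\perp,\qquad\frac1\pi\int_{\mathbb R^n}\kappa\,d\xi=\frac12\int_{|\xi_\perp|<1}\rho^2\,d\xi_\perp .$$
For $d=2$ there is no integration over $\xi_\perp$, and $\rho=1$.

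Let $\langle\,\cdot\,\rangle$ denote the average over $\{|\xi_\perp|<1\}$ with weight $\rho^2$. The mean of $|\xi_\perp|^2$ over the unit ball of $\mathbb R^{d-2}$ is $(d-2)/d$. Hence
$$\langle\rho^{-2}\rangle=\frac d2 .$$
The function $x\mapsto\min\{1,x^{3/4}\}$ is increasing and concave, and $|q'|\le|q|$. By Lemma 4.4 and Jensen's inequality,
$$\frac{\mathcal I[f]}{W_\Omega(1)}=2\int\big\langle\Phi(|q'|/\rho)\big\rangle\,d\mathsf p(q)\le30\int\min\Big\{1,\Big(\frac d2|q|^2\Big)^{3/4}\Big\}\,d\mathsf p(q).$$
By (2.5), the right-hand side is at most $190\,\beta_\Omega(d/2)$. In view of (4.3), Theorem 1.3 is proved. ∎

## §5. Proof of Theorem 1.4

In this section $\xi\in\mathbb R^d$. Let $g(\xi)=(E-|\xi|^2)_+^{\sigma/2}$, and use the same letter for the corresponding Fourier multiplier. Let $u_n$ be orthonormal Dirichlet eigenfunctions of $\Omega$, extended by zero.

The probability measure $(2\pi)^{-d}|\hat u_n(\xi)|^2\,d\xi$ gives $|\xi|^2$ the mean value $\lambda_n$. The function $x\mapsto(E-x)_+^{\sigma/2}$ is convex, since $\sigma\ge2$. By Jensen's inequality,
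$$(E-\lambda_n)_+^{\sigma/2}\le\langle gu_n,u_n\rangle=\langle\chi g\chi u_n,u_n\rangle .$$
Squaring and summing over $n$, we obtain
$$\sum_n(E-\lambda_n)_+^\sigma\le\|\chi g\chi\|_2^2=\frac{|\Omega|}{(2\pi)^d}\int d\mathsf p(q)\int g\big(\xi+\tfrac q2\big)\,g\big(\xi-\tfrac q2\big)\,d\xi .$$
By the inequality between the arithmetic and geometric means,
$$g\big(\xi+\tfrac q2\big)\,g\big(\xi-\tfrac q2\big)\le\big(E-\tfrac14|q|^2-|\xi|^2\big)_+^\sigma .$$
Therefore
$$\sum_n(E-\lambda_n)_+^\sigma\le|\Omega|\,I_{\sigma,d}(E)\int\Big(1-\frac{|q|^2}{4E}\Big)_+^{\sigma+d/2}\,d\mathsf p(q).$$
It remains to use $(1-x)_+\le e^{-x}$ and (2.1). ∎

## §6. Proofs of Theorem 1.5 and Corollary 1.6

*Proof of Theorem 1.5.* Write $d=d_1+d_2$, $b_j=\beta_{\Omega_j}(\tau)$ and $I_\sigma=I_{\sigma,d_2}(E)$. Separation of variables gives
$$\mathcal N_{\Omega_1\times\Omega_2}(E)=\sum_{n:\ \lambda_n(\Omega_2)<E}\mathcal N_{\Omega_1}\big(E-\lambda_n(\Omega_2)\big). \tag{6.1}$$
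For $x>0$, we apply Theorem 1.3, and then (2.4) with $\ell^2=d_1/(2x\tau)$. This gives
$$\mathcal N_{\Omega_1}(x)\le C_{d_1}|\Omega_1|\left((1+190\,b_1)\,x^{d_1/2}+190\,b_1\sqrt{\frac{d_1}{2\tau}}\;x^{(d_1-1)/2}\right). \tag{6.2}$$

Both exponents $\sigma=d_1/2$ and $\sigma=(d_1-1)/2$ are at least $2$, and both satisfy $(2\sigma+d_2)/(8E)\ge\tau$. We substitute (6.2) into (6.1) and apply Theorem 1.4 to $\Omega_2$ with these two exponents. Since $\beta_{\Omega_2}$ is increasing,
$$\mathcal N_{\Omega_1\times\Omega_2}(E)\le C_{d_1}|\Omega_1||\Omega_2|\,(1-b_2)\left((1+190\,b_1)\,I_{d_1/2}+190\,b_1\sqrt{\frac{d_1}{2\tau}}\;I_{(d_1-1)/2}\right).$$

By Fubini's theorem, $C_{d_1}I_{d_1/2}=C_dE^{d/2}$. Differentiating $I_{d_1/2}$ with respect to $E$ gives
$$I_{d_1/2-1}=\frac d{d_1E}\,I_{d_1/2}.$$
By the Cauchy–Schwarz inequality, $I_{(d_1-1)/2}^2\le I_{d_1/2}\,I_{d_1/2-1}$. Hence, as $d\ge6$,
$$\sqrt{\frac{d_1}{2\tau}}\;\frac{I_{(d_1-1)/2}}{I_{d_1/2}}\le\sqrt{\frac d{2\tau E}}=\sqrt{\frac{4d}{d-1}}<2.2 .$$
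Since $190\cdot3.2=608$, the theorem follows. ∎

*Proof of Corollary 1.6.* Keep the notation $b_1,b_2$, and put $s=\sqrt{2\tau}$. Let $\delta_1,\delta_2$ be the functions $\delta$ of §2 for $\Omega_1,\Omega_2$.

For a set of finite perimeter, with reduced boundary $\partial^*\Omega_1$ and unit normal $\nu$, one has
$$\|\chi-\chi(\cdot-h)\|_{L^1}\le\int_{\partial^*\Omega_1}|h\cdot\nu|\,;$$
see [Gal]. By (2.2), this gives $b_1\le sP/|\Omega_1|$.

Let $a$ be the distance between the two hyperplanes, and let $h_1$ be the component of $h$ normal to them. Then $\delta_2(mh)=1$ for $m=\lceil a/|h_1|\rceil$, so (2.3) gives
$$\delta_2(h)\ge\frac{|h_1|}{|h_1|+a}.$$
A standard Gaussian variable has modulus less than $10^{-3}$ with probability less than $10^{-3}$. Put $x=10^{-3}s/a$, so that $x\ge10^4b_1$ by hypothesis. From (2.2) we get $b_2\ge(1-10^{-3})\,x/(1+x)$, and hence
$$1-b_2\le\frac{1+10^{-3}x}{1+x}\le\frac{1+10\,b_1}{1+10^4\,b_1}.$$
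As $0<b_1<1$, we have $(1+608\,b_1)(1+10\,b_1)<1+10^4\,b_1$. The corollary now follows from Theorem 1.5. ∎

## References

[Atk] F. V. Atkinson, *Discrete and continuous boundary problems*, Academic Press, 1964.

[Bau] M. Baur, *Exact Weyl formula for rectifiable Jordan domains*, arXiv:2612.01944.

[Ber] F. A. Berezin, *Covariant and contravariant symbols of operators*, Math. USSR-Izv. **6** (1972), 1117–1151.

[CH] R. Courant and D. Hilbert, *Methods of mathematical physics*, Vol. I, Interscience, 1953.

[FLPS23] N. Filonov, M. Levitin, I. Polterovich and D. A. Sher, *Pólya's conjecture for Euclidean balls*, Invent. Math. **234** (2023), 129–169.

[FLPS26] N. Filonov, M. Levitin, I. Polterovich and D. A. Sher, *Pólya's conjecture for Dirichlet eigenvalues of annuli*, J. London Math. Soc. **113** (2026).

[FL] R. L. Frank and S. Larson, *Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains*, Invent. Math. **241** (2025).

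[FLP] R. L. Frank, S. Larson and P. Pfeiffer, *Improved semiclassical eigenvalue estimates for the Laplacian and the Landau Hamiltonian*, J. Spectr. Theory **16** (2026), 243–270.

[Gal] B. Galerne, *Computation of the perimeter of measurable sets via their covariogram. Applications to random sets*, Image Anal. Stereol. **30** (2011), 39–51.

[GK] I. C. Gohberg and M. G. Kreĭn, *Theory and applications of Volterra operators in Hilbert space*, Amer. Math. Soc., 1970.

[HW] X. He and Z. Wang, *Pólya's conjecture for thin products*, arXiv:2402.12093.

[JL] R. Jiang and F. Lin, *Pólya's conjecture up to ε-loss and quantitative estimates for the remainder of Weyl's law*, arXiv:2507.04307.

[Lap] A. Laptev, *Dirichlet and Neumann eigenvalue problems on domains in Euclidean spaces*, J. Funct. Anal. **151** (1997), 531–545.

[LS] A. Laptev and Yu. Safarov, *Szegő type limit theorems*, J. Funct. Anal. **138** (1996), 544–559.

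[Li] Y. Li, *Pólya's conjecture for Dirichlet eigenvalues of spherical shells and Aharonov–Bohm annuli*, arXiv:2610.27707.

[LY] P. Li and S.-T. Yau, *On the Schrödinger equation and the eigenvalue problem*, Comm. Math. Phys. **88** (1983), 309–318.

[Pol54] G. Pólya, *Mathematics and plausible reasoning*, Vol. II, Princeton University Press, 1954.

[Pol61] G. Pólya, *On the eigenvalues of vibrating membranes*, Proc. London Math. Soc. (3) **11** (1961), 419–433.

[Spe] R. Speciel, *Planar Dirichlet eigenvalue bounds from a trace identity*, arXiv:2610.05636.

[TW] Q. Tang and Z. Wang, *Strict Dirichlet Pólya inequality for simply connected planar domains*, arXiv:2610.13139.
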